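\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{Assumption}{Assumption}
\newtheorem*{Notation}{Notation}
\newtheorem*{Remark}{Remark}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}\newcommand{\cU}{\mathcal U}
\newcommand{\bbD}{\mathbb D}\newcommand{\bbE}{\mathbb E}\newcommand{\bbH}{\mathbb H}
\newcommand{\bbR}{\mathbb R}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\sS}{\mathsf S}\newcommand{\dd}{\mathrm d}\newcommand{\rb}{\bar r}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand\Re{\operatorname{Re}}\renewcommand\Im{\operatorname{Im}}
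\let\a=\alpha \let\d=\delta \let\e=\varepsilon \let\g=\gamma \let\s=\sigma \let\l=\lambda

\title[Disc limits for non-regularised Hastings-Levitov growth]
{Disc limits for non-regularised Hastings-Levitov planar growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Hastings-Levitov model HL($\a$), without regularisation, for fixed small $\a>0$.
For a class of smooth particles with power-law tails we prove that the clusters converge to
discs, both in the small particle limit and, almost surely, as the number $n$ of particles tends
to infinity. The convergence has a polynomial rate, and the radius is of order $n^{1/\a}$. In this
setting, this confirms the stable phase predicted by Hastings and Levitov. The same results hold
for slit particles if the derivative of the cluster map is evaluated at any fixed fraction of the
height of the new slit. The proof rests on an energy estimate for the linearised particle
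dynamics, which holds however rough the cluster is on scales above the particle size.
\end{abstract}

\maketitle

\section{Introduction}
The models HL($\a$) of M. Hastings and L. Levitov \cite{HL} build a planar cluster by composing
random conformal maps. On the basis of simulations and of a continuum approximation, their authors
predicted that the clusters are asymptotically round for $\a<1$, and irregular for $\a>1$. When
$\a=0$ the maps are independent. Convergence to a disc was then proved by J. Norris and A. Turner
\cite{NT}, and the fluctuations were identified by V. Silvestri \cite{Si}, who singled out the
non-regularised models with $\a>0$ as the main open problem in the area. These are the subject of
the present paper.

Write $\bbD$ for the open unit disc and $D_0=\{|w|>1\}$. A particle of capacity $\l$ is encoded by
a conformal map $F^{(\l)}$ of $D_0$ into itself with $F^{(\l)}(w)=e^\l w+O(1)$ at infinity. Fix a
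family of such maps, parameters $\a,c>0$, and independent uniform angles $(\Theta_n)_{n\ge1}$.
Starting from $\Phi_0(w)=w$, set
\begin{equation}\label{model}
\Phi_n(w)=\Phi_{n-1}\big(e^{i\Theta_n}F^{(c_n)}(e^{-i\Theta_n}w)\big),\qquad
c_n=\frac{c}{|\Phi_{n-1}'(e^{i\Theta_n})|^{\a}} .
\end{equation}
The cluster is $K_n=\mathbb C\setminus\Phi_n(D_0)$, and we call $R_n=\Phi_n'(\infty)$ its radius.
We denote the Hausdorff distance by $d_H$. Our results concern two kinds of particles.

\subsection*{Smooth particles}
The basic example is
\begin{equation}\label{example}
F^{(\l)}(w)=w\exp\bigg(\l\int_2^\infty\frac{e^{s\sqrt\l}w+1}{e^{s\sqrt\l}w-1}\,
\frac{\dd s}{\sqrt2\,s^{3/2}}\bigg).
\end{equation}
This attaches a bump of height and width of order $\sqrt\l$, with a thin tail along the circle.
Such a particle changes $\log|\Phi_n'|$ by an amount of order one on an arc of its own size, so the
feedback in \eqref{model} does not weaken as $c\to0$.

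\begin{Theorem*}[Smooth particles]
Consider HL($\a$) with the particles \eqref{example}. There exist $\a_0,c_0>0$ such that, for each
$\a\in(0,\a_0]$,
\[ \sup_{n\ge0}\,d_H\big(K_n/R_n,\overline\bbD\big)\longrightarrow0
\quad\text{in probability as }c\to0 . \]
Moreover, for each fixed $c\le c_0$, almost surely $K_n/R_n\to\overline\bbD$ and
$R_n\asymp n^{1/\a}$ as $n\to\infty$.
\end{Theorem*}
Theorem \ref{main} below gives a rate of convergence, and applies to a class of smooth particles
which contains arbitrarily good approximations of slits.

\subsection*{Slit particles}
For true slits $|\Phi_n'|$ has zeros and singularities on the unit circle. We can treat this case
if the distortion is measured at a point of the new particle other than its base. Fix $\s\ge0$,
and let $c_n$ be the solution of
\begin{equation}\label{implicit}
c_n=c\,\big|\Phi_{n-1}'\big(e^{\s\sqrt{c_n}+i\Theta_n}\big)\big|^{-\a},
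\end{equation}
which exists and is unique for small $\a$. For $\s=0$ this is \eqref{model}. A slit of capacity
$\l$ has length about $2\sqrt\l$, so $\s=1$ corresponds to its midpoint.

\begin{Theorem*}[Slit particles]
For every $\s>0$, the conclusions of the previous theorem hold for slit particles with the rule
\eqref{implicit}, with $\a_0$ and $c_0$ depending on $\s$.
\end{Theorem*}
We stress that $\a_0$ is small, so that we do not reach the conjectured threshold $\a=1$, and that
slits and other compactly supported particles are not covered when $\s=0$.

\subsection*{Overview of related work}
L. Carleson and N. Makarov \cite{CM}, and S. Rohde and M. Zinsmeister \cite{RZ}, proved growth and
dimension bounds for regularised models. The idea of evaluating the derivative at an implicitly
defined distance from the circle, as in \eqref{implicit}, comes from their work.

To our knowledge, the disc limits in the literature for $\a>0$ all replace $e^{i\Theta_n}$ in the
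definition of $c_n$ by a point whose distance $\varsigma$ from the circle is much larger than the
particle. F. Johansson Viklund, A. Sola and A. Turner \cite{JST} take
$\varsigma\gg(\log\frac1c)^{-1/2}$, and G. Liddle and A. Turner \cite{LT} study a strongly
regularised model with $c$ fixed. The best results are due to J. Norris, V. Silvestri and A. Turner
\cite{NST1,NST2}. They prove the disc limit for all $\a<1$ and $\varsigma\ge c^{1/2-\e}$, and a
fluctuation theorem for larger $\varsigma$. They also note in \cite{NST1} that regularisation can be
exchanged for a flattening of the particles to width $\varsigma$; the maps \eqref{example} are
mixtures of their spread-out particles. In that regime the normalised derivative is uniformly close
to $1$, and one can linearise around the growing disc. This is no longer so at the particle scale,
which is posed as an open problem in both \cite{JST} and \cite{NST1}. For very different behaviour
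in a related model with vanishing regularisation, see \cite{STV}.

We linearise instead around the random trajectory itself, and show that a single particle has
little influence on the cluster. Concentration follows from the Efron-Stein inequality, and
rotation invariance identifies the limit. This scheme is borrowed from stochastic homogenisation
(see \cite{GO}). The difficulty is that the linearised dynamics has unbounded coefficients, because
the cluster has rough regions of every size. We bound the expected total roughness that a point
meets before it is swallowed, following it under the inverse maps as in \cite{NT}. The square root
of this expectation is then used as a weight in a Dirichlet energy. The analytic tools are
Uchiyama's lemma (see \cite{Kn}) and a weighted Littlewood-Paley inequality in the spirit of
\cite{CWW}, which we prove by the Bellman function method \cite{NTV}.

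\subsection*{Organization of the paper}
Section \ref{S2} contains the assumptions, the precise theorem and the deterministic estimates. The
roughness bound is proved in Section \ref{S3} and the energy estimate in Section \ref{S4}. We deduce
the theorem in Section \ref{S5}, and list open questions in Section \ref{S6}. The examples are
checked in Appendix \ref{Aex}, and Appendix \ref{Aharm} proves a lemma needed only when $\s>0$.

\section{Preliminary estimates}\label{S2}
We use the coordinate $z=x+iy$ in the upper half-plane $\bbH$, with $w=e^{-iz}$, and set
$\la z\ra=\dist(z,2\pi\bbZ)$. The value at $\infty$ of a $2\pi$-periodic function is its limit as
$y\to\infty$. Area integrals $\iint$ are over one period unless otherwise stated. Define $k_\l$ by
\[ F^{(\l)}(e^{-iz})=e^{-i(z+k_\l(z))},\qquad k_\l(\infty)=i\l , \]
so that $k_\l$ is periodic and $\Im k_\l>0$. Put $\dot k_\l=\l\,\partial_\l k_\l$. Let
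$\sS(z)=-\cot(z/2)$, whose imaginary part is the periodic Poisson kernel with mean $1$. From now on
$\s\ge0$ is fixed, and $c_n$ is given by \eqref{implicit}.

\begin{Assumption}\label{As1}
The functions $k_\l(z)$, $k_\l'(z)$ are $C^1$ in $(\l,z)\in(0,1]\times\bbH$, and
$\Re(1+k_\l')>0$. There are $\Lambda\ge1$ and $\beta\in(1,2)$ such that, whenever
$y\ge\s\sqrt\l/2$ or $\la z\ra\ge\Lambda\sqrt\l$, we have $\Re(1+k_\l'(z))\ge1/\Lambda$ and
\begin{equation}\label{far}
\Big|\frac{\dd^j}{\dd z^j}\big(\varphi(z)-\l\sS(z+i\sqrt\l)\big)\Big|
\le\frac{\Lambda\,\l^{(1+\beta)/2}}{(\la z\ra+\sqrt\l)^{\beta+j}},
\qquad \varphi\in\{k_\l,\dot k_\l\},\quad 0\le j\le3 .
\end{equation}
\end{Assumption}

\begin{Assumption}\label{As2}
If $\s=0$, then $k_\l$ extends holomorphically across $\bbR$, Assumption \ref{As1} holds on
$\overline\bbH$, and
\begin{equation}\label{tail}
\Im k_\l(x)\ge\frac{\l^{(1+\beta)/2}}{\Lambda(\la x\ra+\sqrt\l)^{\beta}},\qquad x\in\bbR .
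\end{equation}
\end{Assumption}

\begin{Theorem}\label{main}
Under Assumptions \ref{As1} and \ref{As2} there exist $\a_0,c_0,\kappa_0>0$, depending only on
$\s,\Lambda,\beta$, with the following property. For each $\a\in(0,\a_0]$ there is $C(\a)<\infty$
such that, for all $c\le c_0$:
\begin{itemize}
\item[(i)] with probability at least $1-C(\a)c^{\kappa_0}$, for all $n\ge0$,
\[ d_H\big(K_n/R_n,\overline\bbD\big)\le C(\a)\Big(\frac c{1+cn}\Big)^{\kappa_0},\qquad
\frac1{C(\a)}\le\frac{R_n}{(1+cn)^{1/\a}}\le C(\a) ; \]
\item[(ii)] almost surely, $d_H(K_n/R_n,\overline\bbD)=O(n^{-\kappa_0})$ and $R_n\asymp n^{1/\a}$
as $n\to\infty$.
\end{itemize}
\end{Theorem}

\begin{Notation}
We shall fix constants $\vartheta,M_1,M_2$ (Lemma \ref{Lstep}), $\g$ (Section \ref{S4}), $T$
(Section \ref{S5}) and $q\ge4$ (Section \ref{S4}), in this order. Then $\a_0$ is taken small in
terms of all of them, and finally $c_0$ is taken small. All statements are for $\a\le\a_0$ and
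$c\le c_0$. In particular $\theta:=q\a$ is as small as we wish. The constants $C$, and those
implicit in $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $\s,\Lambda,\beta$. They do not
depend on $T,q,\a,c$, or on the cluster, unless this is indicated.
\end{Notation}

\subsection{The state space}
A \emph{state} is a function $\ell(z)=\log\Phi'(e^{-iz})$ with $\ell(\infty)\ge0$, where $\Phi$ is
univalent on $D_0$ and fixes $\infty$. By Koebe's distortion theorem, Cauchy's estimates and
periodicity, there is an absolute constant $M_0$ such that
\begin{equation}\label{koebe}
|\ell^{(j)}(z)|\le M_0e^{-y/2}y^{-j},\qquad j=1,2 .
\end{equation}
We define the local capacity, the local particle size and a modified height by
\[ r(z)=c\,e^{-\a\Re\ell(z)},\qquad \d(z)=\sqrt{r(z)},\qquad d(z)=y+\vartheta\d(z), \]
where $\vartheta\in(0,1]$. Set
\[ \cU=\{y>\s\d(z)\},\qquad \cU'=\{y\ge\tfrac34\s\d(z)\},\qquad \cB=\{y\ge(4\s+1)\d(z)\}. \]
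By \eqref{koebe} we have $y\,\partial_y\log(y/\d)=1+O(\a)$, so each of these sets is the region above
a graph. Let $\hat x$ be the point of $\partial\cU$ with real part $x$, and put $\rho(x)=r(\hat x)$.
Then $\rho(x)$ is the unique solution of \eqref{implicit} for the angle $-x$. When $\s=0$ we simply
have $\cU=\bbH$, $\cU'=\overline\bbH$ and $\hat x=x$.

Let $\cK$ be the set of states which are holomorphic near $\cU'$ and satisfy
\begin{equation}\label{class}
|\ell^{(j)}|\le M_j\,d^{-j}\quad\text{on }\cU',\qquad j=1,2 .
\end{equation}
If $\s>0$ we take $\vartheta=1$, and by \eqref{koebe} we can choose $M_1,M_2$ so that all states
belong to $\cK$. For $z\in\cU'$ and $x\in\bbR$ write
\[ L=L(z,x)=\la z-x\ra+\d(z). \]

\begin{Lemma}\label{Lslow}
There is $M=M(\vartheta,M_1)$ such that, with $\e=M\a$, for all $\ell\in\cK$ and $z,z'\in\cU'$,
\begin{equation}\label{slow}
\Big(\frac{r(z')}{r(z)}\Big)^{\pm1}\le\Big(2+\frac{2\la z-z'\ra}{\d(z)}\Big)^\e,\qquad
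\Big(\frac{r(z)}{r(\infty)}\Big)^{\pm1}\le\Big(2+\frac1{d(z)}\Big)^\e .
\end{equation}
\end{Lemma}
\begin{proof}
By \eqref{class}, $|\nabla\d|\le1/2$ on $\cU'$. Hence $d(z+it)\ge d(z)+t/2$, and
$|\ell(z+it)-\ell(z)|\le2M_1\log(1+t/d(z))$. With $t=1$ and \eqref{koebe} this gives the second
bound. For the first, assume $|z-z'|=\la z-z'\ra$, take $t=\d(z)+|z-z'|$, and go from $z$ to $z'$
through $z+it$ and $z'+it$. If $A=|\ell(z)-\ell(z')|$, then $d(z')\ge\vartheta\d(z)e^{-\a A/2}$, so
\[ A\le4M_1\log\big(1+t/(\vartheta\d(z))\big)+\a M_1A+M_0 . \]
The claim follows since $\a M_1\le1/2$.
\end{proof}

Since $\e$ is small and $d\ge\vartheta\sqrt r$, the lemma gives, on $\cU'$,
\begin{gather}
r(\infty)^{1+\e}\lesssim r\lesssim r(\infty)^{1-\e},\label{sizes}\\
L\asymp\la z-x\ra+\sqrt{\rho(x)},\qquad
\Big(\frac{\rho(x)}{r(z)}\Big)^{\pm1}\le\bigg(\frac{CL}{\d(z)\vee\sqrt{\rho(x)}}\bigg)^\e .
\label{slow2}
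\end{gather}
In particular all particles are small. On the vertical line over $x$, with $t=1+y/\sqrt{\rho(x)}$,
we get
\begin{equation}\label{vert}
d\asymp t\sqrt{\rho(x)},\qquad \d/d\lesssim t^{-3/4},\qquad r^q\lesssim\rho(x)^qt^{q\e}.
\end{equation}
Integrating first over vertical lines, we deduce that for every $x$
\begin{equation}\label{basic}
\iint_\cU\Big(\frac\d d\Big)^{3/2}\frac1{L^2}\lesssim
\int_0^{2\pi}\frac{\sqrt{\rho(x')}\,\dd x'}{(\la x'-x\ra+\sqrt{\rho(x)})^2}\lesssim1 .
\end{equation}

\subsection{Adding one particle}
Given $\ell\in\cK$, $x\in\bbR$ and $t\in[0,1]$, set
\begin{equation}\label{step}
\l=\rho(x),\qquad k=t\,k_\l(\cdot-x),\qquad f(z)=z+k(z),\qquad \ell_+=\ell\circ f+\log f'-ik .
\end{equation}
As $\Re f'>0$, the map $f$ is univalent and $\ell_+$ is a state. Quantities associated with $\ell_+$
carry the subscript $+$. One step of the model is given by $t=1$ and $x$ uniform. The other values
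of $t$ will be used to remove a particle continuously. The next lemma is the only place where
\eqref{tail} is used.

\begin{Lemma}\label{Lstep}
The constants $\vartheta,M_1,M_2$ can be chosen so that $\ell_+\in\cK$ always. Moreover
$\cU_+\subset\cU'$ and $f(\cU_+)\subset\cU$. On $\cU'$ the ratios $(\d\circ f)/\d$ and $\d_+/\d$ lie
in $[\frac45,\frac54]$, and
\begin{equation}\label{kineq}
|k|\lesssim\d,\qquad |k^{(j)}|\lesssim\frac{\Im k}{(y+\d)^j}\quad(1\le j\le3),\qquad
|\d_+-\d\circ f|\lesssim\a\Im k .
\end{equation}
\end{Lemma}
\begin{proof}
In this proof the implicit constants do not depend on $\vartheta,M_1,M_2$. This is true of
\eqref{sizes} and \eqref{slow2} once $\a$ is small. Let $z\in\cU'$. If
$\la z-x\ra\le\Lambda\sqrt\l$, then $\d(z)\ge\frac23\sqrt\l$ by \eqref{slow2}, and so
$y\ge\s\sqrt\l/2$. Thus the bounds of Assumption \ref{As1} always apply at $z-x$. They give
\begin{equation}\label{kbound}
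|k^{(j)}(z)|\lesssim t\l L^{-1-j}\qquad(y\le2,\ 0\le j\le3),
\end{equation}
and $|k|\lesssim\l$ for $y\ge2$. Hence $|k|\lesssim\d$, by \eqref{sizes} and \eqref{slow2}.

Since $\Im k\ge0$, we have $|k^{(j)}|\lesssim y^{-j}\Im k$. This is the second bound in
\eqref{kineq}, unless $\s=0$ and $y\le\d$. In that case put $s=L/\sqrt\l\gtrsim1$. By \eqref{tail}
and Poisson's formula $\Im k\gtrsim t\sqrt\l\,s^{-\beta}$, while $\d\lesssim\sqrt\l\,s^\e$. Therefore
$\d^j|k^{(j)}|\lesssim s^{\beta-1-j+j\e}\Im k\lesssim\Im k$, because $\e\le2-\beta$.

The lower bound on $\Re f'$ gives $|\log f'|\lesssim|k'|\lesssim1$. Also $|\ell\circ f-\ell|$ is
bounded independently of $\a$, by \eqref{koebe} if $\s>0$ and by \eqref{class} and Lemma \ref{Lslow}
if $\s=0$. As $\d_+=(\d\circ f)\,|f'|^{-\a/2}e^{-\a\Im k/2}$, we obtain the bounds on the ratios and
the last bound in \eqref{kineq}. If $\s>0$, it follows that $y<\s\d_+$ on $\partial\cU'$, so
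$\cU_+\subset\cU'$. On $\cU_+$ we have $\s\,\d\circ f\le\s\d_++\Im k<\Im f$, so
$f(\cU_+)\subset\cU$. We also get
\begin{equation}\label{descent}
d_+\le d\circ f-\tfrac12\Im k\quad\text{on }\cU' .
\end{equation}

It remains to prove \eqref{class} for $\ell_+$ when $\s=0$. Where $y\ge\vartheta\d_+$ it follows
from \eqref{koebe}, if $M_j\ge4M_0$. Elsewhere $d_+\asymp\vartheta\d$. Put
$\omega=\Im k/d_+\lesssim1/\vartheta$. By \eqref{kineq}, $d_+^{j-1}|k^{(j)}|\lesssim\vartheta\omega$,
and we fix $\vartheta$ so small that $|k'|\le\omega/4$. Then by \eqref{descent}
\[ \frac{|f'|\,d_+}{d\circ f}\le\frac{1+\omega/4}{1+\omega/2}\le1-\frac\omega{C(\vartheta)} . \]
Differentiating \eqref{step}, we find
\[ d_+|\ell_+'|\le M_1\Big(1-\frac\omega{C(\vartheta)}\Big)+C\omega,\qquad
d_+^2|\ell_+''|\le M_2\Big(1-\frac\omega{C(\vartheta)}\Big)+C(M_1+1)\omega . \]
It suffices to take $M_1$ large, and then $M_2$ large.
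\end{proof}

The model is thus a Markov chain $(\ell_n)$ in $\cK$, driven by $x_n=-\Theta_n$ and started from
$0$. We shall consider it from an arbitrary initial state in $\cK$. From now until Section \ref{S5}
we take $t=1$ in \eqref{step}.

Let $h$ be the Poisson integral of $\rho$ in $\bbH$. Let $H$ be the bounded harmonic function in
$\cU$ with boundary values $r^q$. We measure the roughness of the cluster below $z\in\cU$ by
\[ \Xi(z)=H(z)/r(z)^q . \]
Since $r^q$ is subharmonic, $\Xi\ge1$. The following lemma is immediate for $\s=0$, and is proved
in Appendix \ref{Aharm} for $\s>0$.

\begin{Lemma}\label{Lharm}
There is a conformal map $\chi:\bbH\to\cU$, commuting with translation by $2\pi$, which is
bi-Lipschitz with constant $C$. For $z\in\cB$, all points within distance $y/4$ of $z$ lie in $\cU$,
at distance $\asymp y$ from $\partial\cU$. On $\cU$ we have $r\lesssim h$, and the Poisson integral of
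$\rho^q$ in $\bbH$ is $\lesssim H$.
\end{Lemma}

Say that $Z=X+iY\in\cU$ \emph{survives} a step if $Z\in f(\cU_+)$, and that it is \emph{killed}
otherwise. If it survives, set $Z_+=f^{-1}(Z)$ and $\mu=\Im k(Z_+)/d(Z)$. If it is killed, set
$\mu=1$. When following a point we write $d,r$ for $d(Z),r(Z)$, and $d_+,r_+$ for
$d_+(Z_+),r_+(Z_+)$.

\begin{Lemma}\label{Lflow}
We have $\bbE\mu\gtrsim r/d$. If $Z$ survives, then
\[ Y_+\le(1-\mu)Y,\qquad d_+\le(1-\tfrac\mu2)d,\qquad \log(r_+/r)=-\a\mu d+O(\a\mu),\qquad
\mu d\lesssim\mu+\l . \]
\end{Lemma}
\begin{proof}
The displayed bounds follow from $Y_+=Y-\mu d$, \eqref{kineq} and \eqref{descent}, together with
$|k|\lesssim\l$ for $y\ge1$. Next, $\Im k$ varies by a bounded factor along $[Z_+,Z]$ and along
$[Z,Z+i\d]$. This follows from Harnack's inequality if $\s>0$, and from \eqref{kineq} if $\s=0$. Since
$|k|\lesssim d$, we get $\mu\gtrsim\Im k(Z+i\d)/d$ whether or not $Z$ survives. By \eqref{far},
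$\Im k(x+iA\sqrt\l)\gtrsim\sqrt\l$ for a large constant $A$. Harnack's inequality and \eqref{slow2}
then give $\Im k(Z+i\d)\gtrsim\rho(x)\Im\sS(Z+i\d-x)$. Averaging over $x$, we obtain
$\bbE\mu\gtrsim h(Z+i\d)/d\gtrsim r/d$.
\end{proof}

On $f(\cU_+)$ define
\[ u=(\log f'-ik)\circ f^{-1},\qquad v=\dot k_\l(f^{-1}(\cdot)-x), \]
so that $\ell_+\circ f^{-1}=\ell+u$. Let $\tau=(\beta-1)/2$. For $z\in\cU$ put $z^*=z$ if $z\in\cB$,
and $z^*=z+i\d(z)$ otherwise.

\begin{Lemma}\label{Lker}
If $z$ survives, then
\begin{align}
v^{(j)}(z)&=\l\,\sS^{(j)}(z^*-x)+O\big(\l L^{-1-j}(\d/L)^\tau\big)\qquad(y\le2,\ 0\le j\le2),
\label{vexp}\\
u'(z)&=\l\,(\sS''-i\sS')(z^*-x)+O\big(\l L^{-3}(\d/L)^\tau\big).\label{uexp}
\end{align}
The main terms are $O(\l L^{-1-j})$ and $O(\l L^{-3})$ respectively.
\end{Lemma}
\begin{proof}
Let $y\le2$. By Lemma \ref{Lstep}, $L(z_+,x)\asymp L$, and by \eqref{slow2},
$\sqrt\l/L\lesssim(\d/L)^{1/2}$. By the chain rule and \eqref{kbound}, $v^{(j)}(z)$ differs from
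$\dot k_\l^{(j)}(z_+-x)$ by $O(\l^2L^{-3-j})$. By \eqref{far}, the latter is
$\l\sS^{(j)}(z_+-x+i\sqrt\l)+O(\l L^{-1-j}(\sqrt\l/L)^{2\tau})$. The segment from
$z_+-x+i\sqrt\l$ to $z^*-x$ has length $O(\d+\sqrt\l)$, and it stays at distance $\gtrsim L$ from
$2\pi\bbZ$. Indeed, either it is much shorter than $L$, or $L\asymp\sqrt\l\asymp\d$ and both
endpoints have imaginary part $\gtrsim L$. This proves \eqref{vexp}. The same argument, applied to
$u'\circ f=k''/f'^2-ik'/f'$, proves \eqref{uexp} for $y\le2$. For $y\ge2$ the error in \eqref{uexp}
is periodic, holomorphic and zero at $\infty$, so it is $O(\l\d^\tau e^{-y})$.
\end{proof}

\begin{Remark}
If $z$ is killed, we \emph{define} $v^{(j)}(z)$ and $u'(z)$ to be the main terms above. The
expansions can then be averaged over all $x$. Points with $y\ge1$ always survive.
\end{Remark}

\section{Roughness along a trajectory}\label{S3}
Let $Z_n$ be the successive positions of a point $Z\in\cU$. Write $d_n,r_n,\Xi_n$ for the values at
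$Z_n$ in the state $\ell_n$, with $d_n=r_n=\Xi_n=0$ once the point has been killed. Let
$\|\cdot\|_2$ be the norm of $L^2(\dd x/2\pi)$. The roughness $\Xi$ need not be bounded, but the
following result says that it is bounded on average in time.

\begin{Proposition}\label{Prough}
For all $\ell\in\cK$ and $Z\in\cU$,
\begin{equation}\label{W}
W(\ell,Z):=\bbE\sum_{n\ge0}d_n^3r_n^3\,\Xi_n\lesssim d^4r^2 .
\end{equation}
Moreover, for all $\rb\ge r(\infty)$ and $N\ge1$,
\begin{equation}\label{rho2}
\bbE\sum_{n<N}\|\rho_n\|_2^2\lesssim\rb+N\rb^2 .
\end{equation}
\end{Proposition}

In this section area integrals are over the whole domain, and not over one period. Set
\[ G(z)=\log\Big|\frac{z-\bar Z}{z-Z}\Big|,\qquad \tilde G(z)=\frac{yY}{|z-\bar Z|^2}. \]
Then $\tilde G\le G$, and $G\lesssim\tilde G$ for $y\le Y/2$. If $s$ is the hyperbolic distance in
$\bbH$ from $z$ to $Z$, then $1/\tilde G=4\cosh^2(s/2)\ge e^s$. Our Lyapunov function is
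\[ \cA(\ell,Z)=\iint_\cU U|\ell'|^2,\qquad U(z)=\sqrt{y\,(y\wedge Y)}\;\tilde G(z)\,r(z)^{q-1}. \]
We set $\cA_+=\cA(\ell_+,Z_+)$ if $Z$ survives, and $\cA_+=0$ otherwise.

\begin{Lemma}\label{LA}
We have $\cA\lesssim(Y\wedge1)\,r(Z)^{q-1}$ and
\[ \bbE\cA_+\le\cA-\frac{H(Z)-r(Z)^q}{C\theta^2}+C(q)H(Z). \]
\end{Lemma}
\begin{proof}
We use two elementary bounds:
\begin{equation}\label{Gint}
\int_\bbR G\,\tilde G^{-1/4}\,\dd x\lesssim(y\wedge Y)\Big(\frac yY+\frac Yy\Big)^{1/4},\qquad
\int_0^tG(x+iy)\,\dd y\lesssim\frac{t^2\,Y}{|x-Z|^2}.
\end{equation}
Both follow from $G=\frac12\log(1+4yY/|z-Z|^2)$. For the first, split at $|x-X|=y+Y$ and use
$\int G\,\dd x=2\pi(y\wedge Y)$. For the second, note that $G\lesssim yY/|x-Z|^2$ unless
$|z-Z|\le Y/2$, and that this disc contributes $O(Y)$.

By \eqref{koebe}, $(r(z)/r(Z))^p\le\tilde G(z)^{-1/4}$ for $0\le p\le q$. With \eqref{koebe} and
\eqref{Gint}, this gives $\cA\lesssim Yr(Z)^{q-1}$ and
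\begin{equation}\label{high}
\iint_{y>Y/2}G\,r^q|\ell'|^2\lesssim r(Z)^q\le H(Z).
\end{equation}
If $Y\ge1$, we use instead $r^{q-1}\lesssim r(Z)^{q-1}(1+1/y)^{1/4}$ and
$\int\tilde G\,\dd x\le\pi y$, and find $\cA\lesssim r(Z)^{q-1}$. This proves the first claim. Next,
by \eqref{vert}, the second bound in \eqref{Gint} summed over dyadic $t$, and Lemma \ref{Lharm},
\begin{equation}\label{I}
\begin{split}
I:=\iint_\cU G\,\frac{r^q}{d^2}\Big(\frac\d d\Big)^{\tau/2}
&\lesssim\int_\bbR\rho(x)^{q-1}\int_0^\infty\frac{G(x+iy)\,\dd y}{(1+y/\sqrt{\rho(x)})^{2+\tau/4}}\,\dd x\\
&\lesssim\int_\bbR\frac{Y\rho(x)^q}{|x-Z|^2}\,\dd x\lesssim H(Z).
\end{split}
\end{equation}

Let $U_+(z)$ be the new weight evaluated at $z_+$, or $0$ if $z$ or $Z$ is killed. By conformal
invariance of the Dirichlet integral, $\cA_+=\iint_\cU U_+|\ell'+u'|^2$. Since $f$ contracts
hyperbolic distances, $\tilde G$ does not increase. Hence Lemma \ref{Lflow}, applied to the point
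$z$, gives
\[ U_+\le(1-\mu)^{1/2}e^{C\theta\mu}\,U\le(1-\mu/4)\,U . \]
For $0\le U_+\le U$ and $a,b\in\mathbb C$ one has
\[ U_+|a+b|^2\le U|a|^2-\tfrac12(U-U_+)|a|^2+2U\Re(\bar ab)+2U|b|^2 . \]
Therefore
\begin{equation}\label{three}
\bbE\cA_+-\cA\le-\frac1C\iint_\cU U\,\frac rd\,|\ell'|^2+2\iint_\cU U|\ell'|\,|\bbE u'|
+2\iint_\cU U\,\bbE|u'|^2 .
\end{equation}
Put $\cG=\iint_\cU G\,r^q|\ell'|^2<\infty$. On $\cB\cap\{y\le Y/2\}$ we have $Ur/d\gtrsim Gr^q$. The
rest of $\cU$ contributes $O(H(Z))$ to $\cG$, by \eqref{high}, \eqref{class} and \eqref{I}. So the
first term in \eqref{three} is at most $-\cG/C+CH(Z)$.

Let $P(z)=\bbE[\rho(x)\sS(z-x)]$, so that $\Im P=h$. By \eqref{uexp} and \eqref{slow2},
\[ \bbE u'=(P''-iP')\mathbf 1_\cB+O\big(rd^{-2}(\d/d)^{\tau/2}\big),\qquad
\bbE|u'|^2\lesssim rd^{-3}\,\d/d . \]
As $U\le y\tilde Gr^{q-1}$, the error term and the last term of \eqref{three} contribute $O(I)$. By
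the Cauchy-Schwarz inequality, what remains is at most $2\sqrt{\cG I'}$, where
\[ I'=\iint_\cB\tilde G\,r^{q-2}y^2|P''-iP'|^2
\le C(q)\Big(\iint_\bbH G\,h^{q-2}|P'|^2+(Y\wedge1)\,h(\infty)^q\Big). \]
Here we used $r\lesssim h$. We bounded $y^2|P''|^2$ by a multiple of the mean of $|P'|^2$ over the
disc of radius $y/2$, on which $h$ and $\tilde G$ vary by bounded factors. For $y\ge2$ we also used
$|P'|\lesssim h(\infty)e^{-y}$. Now $\Delta h^q=q(q-1)h^{q-2}|P'|^2$. By Green's formula for the first
term, and by Jensen's and Harnack's inequalities for the second, both are bounded by a multiple of the
Poisson integral of $\rho^q$ at $Z$. Thus $I'\le C(q)H(Z)$, and
\[ \bbE\cA_+\le\cA-\cG/C+C(q)H(Z). \]
Finally, $\Delta r^q=\theta^2r^q|\ell'|^2$, and $G$ dominates the Green function of $\cU$. Hence
$H(Z)-r(Z)^q\le\theta^2\cG/2\pi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prough}]
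All quantities are now evaluated at $Z$. Let $\Pi=d^3r^{3-q}$, with $\Pi_+=0$ if $Z$ is killed. By
Lemmas \ref{Lflow} and \ref{LA}, $\Pi_+\le(1+C\l)\Pi$ and $\cA_+\lesssim(Y\wedge1)r^{q-1}$. Moreover
$(Y\wedge1)\,\bbE\l\lesssim h$, and $hr^{q-1}\lesssim H$ by Lemma \ref{Lharm}. Since
$\Pi H=d^3r^3\Xi$, Lemma \ref{LA} gives
\[ \bbE[\Pi_+\cA_+]\le\Pi\cA-d^3r^3\Big(\frac{\Xi-1}{C\theta^2}-C(q)\,\Xi\Big)
\le\Pi\cA-\frac{d^3r^3}{C\theta^2}\Big(\frac\Xi2-1\Big), \]
as $\theta$ is small in terms of $q$. Summing over time,
\begin{equation}\label{summed}
\bbE\sum_{n<N}d_n^3r_n^3\Xi_n\lesssim(Y\wedge1)\,d^3r^2+\bbE\sum_{n<N}d_n^3r_n^3 .
\end{equation}
By Lemma \ref{Lflow}, $\bbE[d_+^4r_+^2]\le d^4r^2(1-\bbE\mu/2)\le d^4r^2-d^3r^3/C$. So the last sum
is $O(d^4r^2)$, which proves \eqref{W}.

Now divide \eqref{summed} by $Y^3$ and let $Y\to\infty$ with $N$ fixed. Since $r_n(\infty)$ decreases
with $n$, we get $\bbE\sum_{n<N}(r_n^3\Xi_n)(\infty)\lesssim\rb^2+N\rb^3$. By Lemma \ref{Lharm} and
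Jensen's inequality,
\[ \|\rho\|_2^2\lesssim H(\infty)^{2/q}\le(r^3\Xi)(\infty)^{2/3}\le\rb^2+(r^3\Xi)(\infty)/\rb , \]
and \eqref{rho2} follows.
\end{proof}

\section{The linearised dynamics}\label{S4}
Consider a $C^1$ path of initial states in $\cK$, with parameter $t$, whose derivative
$g=\partial_t\ell$ is bounded on $\cU$. We shall only need the two explicit paths of Section
\ref{S5}. Run the chains with the same angles, and set $g_n=\partial_t\ell_n$ and
$\psi_n=\partial_t\rho_n$. The value of $t$ is fixed throughout this section. Differentiating
\eqref{implicit} and using \eqref{koebe}, we find
\begin{equation}\label{psi}
|\psi(x)|\le2\a\,\rho(x)\,|\Re g(\hat x)| .
\end{equation}
Differentiating one step of the model gives
\begin{equation}\label{tangent}
g_+\circ f^{-1}=g+\frac{\psi(x)}\l\,\big(\ell'v+v'-iv\big),\qquad g_+(\infty)=g(\infty)+\psi(x).
\end{equation}
In particular $\sup_{\cU_+}|g_+|\lesssim\sup_\cU|g|$, so the expectations below are finite. At a
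surviving point $(g_+\circ f^{-1})'=g'+\xi$, where
\[ \xi=\frac{\psi(x)}\l\,\big(\ell''v+(\ell'-i)v'+v''\big). \]
By our convention $\xi$ is defined on all of $\cU$. The next two lemmas bound $\xi$ in terms of
$\psi$, and $\psi$ in terms of $g$.

\begin{Lemma}\label{Lsource}
We have
\[ \iint_\cU d^3\,\Xi^{-1/2}\,|\bbE\xi|^2\lesssim\theta^{-2}\|\psi\|_2^2,\qquad
\iint_\cU d^2r\,(d/\d)^{1/2}\,\bbE|\xi|^2\lesssim\|\psi\|_2^2 . \]
\end{Lemma}
\begin{proof}
The function $\ell'v+v'-iv$ is periodic, holomorphic and $O(\l)$ for $y\ge1$. With \eqref{vexp} and
\eqref{class}, this gives
\begin{equation}\label{xi}
|\xi|\lesssim\frac{|\psi(x)|}{d^2L}\quad(y\le2),\qquad |\xi|\lesssim|\psi(x)|e^{-y}\quad(y\ge2).
\end{equation}
The second claim follows from \eqref{basic}, and in the first we need only consider $y\le2$.

Let $Q(z)=\bbE[\psi(x)\sS(z-x)]$. Its Hardy space norm is $O(\|\psi\|_2)$. Let $\psi^*(x)$ be the sum
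of $\sup_y|Q(x+iy)|$ and the Hardy-Littlewood maximal function of $\psi$, so that
$\|\psi^*\|_2\lesssim\|\psi\|_2$. Off $\cB$ we have $d\asymp\d$ and
$|Q^{(j)}(z^*)|\lesssim d^{-j}\psi^*(\Re z)$. Hence, by \eqref{vexp},
\[ |\bbE\xi|\lesssim\big(|\ell''Q|+|Q'|/y+|Q''|\big)\mathbf 1_\cB+d^{-2}(\d/d)^\tau\psi^*(\Re z). \]
The last term contributes $O(\|\psi^*\|_2^2)$, by \eqref{vert}. On $\cB$ we have $d\asymp y$, and the
terms with $Q'$ and $Q''$ contribute $O(\|\psi\|_2^2)$, by Parseval's identity. For the remaining term
we use Carleson's embedding theorem \cite[Chapter II]{Ga}. It suffices to show that the measure
$y^3|\ell''|^2\,\Xi^{-1/2}\mathbf 1_\cB\,\dd x\dd y$ gives mass $O(\theta^{-2}s)$ to each square of
side $s$ based on $\bbR$.

Since $\log r$ and $H$ are harmonic, $\Delta\log\Xi=-|\nabla\log H|^2$. Therefore
\[ \Delta\,\Xi^{-1/2}=\Xi^{-1/2}\big(\tfrac12|\nabla\log H|^2+\tfrac14|\nabla\log\Xi|^2\big)
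\ge\tfrac18\,\theta^2\,\Xi^{-1/2}|\ell'|^2 . \]
As $0<\Xi^{-1/2}\le1$, the Green potential of the left side in $\cU$ is at most $2\pi$. Evaluate it at
a point at height of order $s$ above $\partial\cU$, and use the map $\chi$. This shows that
$\dist(z,\partial\cU)\,|\ell'|^2\,\Xi^{-1/2}\dd x\dd y$ gives mass $O(\theta^{-2}s)$ to each disc of
radius $s$ centred on $\partial\cU$. Finally, for $z\in\cB$, the quantity $y^2|\ell''(z)|^2$ is at
most a multiple of the mean of $|\ell'|^2$ over the disc of radius $y/4$ about $z$. On that disc the
distance to $\partial\cU$ is $\asymp y$, and $\Xi$ varies by a bounded factor, by Harnack's inequality
and \eqref{koebe}. The required bound follows by Fubini's theorem.
\end{proof}

\begin{Lemma}\label{Ltrace}
We have
$\displaystyle\|\psi\|_2^2\lesssim\a^2\Big(\iint_\cU d\,r^2\,\Xi\,|g'|^2+g(\infty)^2\|\rho\|_2^2\Big)$.
\end{Lemma}
\begin{proof}
Let $\phi=\Re(g\circ\chi)-g(\infty)$, and let $\varrho=r\circ\chi$ on $\bbR$. Let $E$ and $A$ be the
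Poisson integrals of $\varrho^2\phi$ and $\varrho^4$. Then
\[ \Delta\frac{E^2}{\sqrt A}=\frac1{\sqrt A}\Big(2|\nabla E|^2-2\,\nabla E\cdot\frac{E\nabla A}A
+\frac34\Big|\frac{E\nabla A}A\Big|^2\Big)\ge\frac23\,\frac{|\nabla E|^2}{\sqrt A}. \]
The boundary values of $E^2/\sqrt A$ are $\varrho^2\phi^2$. So Green's formula gives
$\iint_\bbH y|\nabla E|^2/\sqrt A\le\frac32\int_0^{2\pi}\varrho^2\phi^2\,\dd x$. Since
$\phi(\infty)=0$, we also have
$\int_0^{2\pi}\varrho^2\phi^2\,\dd x=2\iint_\bbH y\,\nabla\phi\cdot\nabla E$. By the Cauchy-Schwarz
inequality,
\[ \int_0^{2\pi}\varrho^2\phi^2\,\dd x\le6\iint_\bbH y\sqrt A\,|\nabla\phi|^2 . \]
As $q\ge4$, Jensen's inequality gives $\sqrt A\le H^{2/q}\circ\chi\le(r^2\Xi)\circ\chi$. Now return to
$\cU$ by Lemma \ref{Lharm}, and use \eqref{psi}.
\end{proof}

Together the two lemmas produce the small factor $\a^2\theta^{-2}=q^{-2}$, at the price of the weight
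$\Xi$. We pay for this weight with Proposition \ref{Prough}. For periodic $\phi$ define
\[ \|\phi\|^2=\iint_\bbH(y\wedge1)^{3/2}|\phi|^2 . \]
By \eqref{koebe}, every state satisfies
\begin{equation}\label{low}
\|\ell'\|\lesssim1,\qquad \|\ell'\mathbf 1_{y\le y_0}\|\lesssim y_0^{1/4}.
\end{equation}
Let $\rb\le c_0$ and $N=\lceil T/\rb\rceil$. By \eqref{sizes}, each step increases
$r(\infty)^{\e-1}$ by $O(\a)$. Hence, deterministically,
\begin{equation}\label{rlow}
r_n(\infty)\gtrsim r_0(\infty)\wedge\rb^{\,10/9}\qquad(n\le N).
\end{equation}

\begin{Proposition}\label{Plin}
There is $\g\in(0,\frac14]$ such that the following holds. Suppose that
$\rb^{\,5/4}\le r(\infty)\le\rb$ and $\rb^{\,-3/4}\le m_0\le\rb^{\,-1}$, and set
\[ \cN^2=g(\infty)^2+\rb^{\,\g-1}m_0^\g\iint_\cU d^2r\Big(1+\frac d{rm_0}\Big)^{1/2}|g'|^2 . \]
Then
\[ \sum_{n<N}\bbE\Big[r_n(\infty)^2\,\big\|g_n'\mathbf 1_{y>\rb^{1/4}}\big\|^2\Big]\lesssim\rb\,\cN^2,
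\qquad \bbE\Big(|g(\infty)|+\sum_{n<N}|\psi_n(x_{n+1})|\Big)^2\lesssim\cN^2 . \]
\end{Proposition}
\begin{proof}
\emph{The weights.} At time $n\le N$, for $z\in\cU_n$, put
\[ m=m_0+n,\qquad s=\frac dr\wedge7(m_0+N),\qquad \Omega=m^{-\g}(m+s)^{2\g},\qquad
V=W(\ell_n,z)^{1/2}, \]
and define
\[ \cE_n=\iint_{\cU_n}\Omega V|g_n'|^2,\qquad \cD_n=\iint_{\cU_n}\Omega\,d\,r^2\,\Xi\,|g_n'|^2 . \]
By \eqref{W}, $V\lesssim d^2r$. By \eqref{rlow} and \eqref{sizes}, $\d\ge\rb^{\,3/4}\ge1/m$. Therefore
\begin{equation}\label{Om}
(m\vee s)^\g\le\Omega\le m^\g\Big(1+\frac d{rm}\Big)^{1/2}\lesssim m^\g(d/\d)^{1/2}.
\end{equation}
In particular $\cE_0\lesssim\rb^{\,1-\g}\cN^2$.

Along a trajectory $s$ does not increase. Indeed, if $d/r<7(m_0+N)$ then $d\lesssim T$, and $d/r$
decreases by Lemma \ref{Lflow}, as $\a T$ is small. Also
$2\g/(m+s)\le2\g r/d+\g/(4m)$, whichever term attains the minimum in $s$. Hence
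\[ \Omega_+\le\Omega\exp\Big(\frac{2\g}{m+s}-\frac\g{2m}\Big)
\le\overline\Omega:=\Omega\exp\Big(\frac{2\g r}d-\frac\g{4m}\Big)\le2\Omega , \]
and $\overline\Omega$ does not depend on the new angle.

\emph{One step.} Here $\bbE$ is the conditional expectation given the first $n$ angles. Let
$V_+=W(\ell_+,z_+)^{1/2}$, or $0$ if $z$ is killed. Then $V_+\lesssim d^2r$. By conformal invariance,
$\cE_{n+1}\le\iint_{\cU_n}\overline\Omega\,V_+|g'+\xi|^2$. The Markov property gives
$\bbE V_+^2=V^2-d^3r^3\Xi$, which we rewrite as
\[ \bbE V_+=(1-\omega)V-\frac{\bbE(V_+-V)^2}{2V},\qquad \omega:=\frac{d^3r^3\Xi}{2V^2}\le\frac12 . \]
The last term in $\bbE V_+$ absorbs the correlation between $V_+$ and $\xi$, because
\[ 2|g'|\,\big|\bbE[(V_+-V)\xi]\big|\le|g'|^2\,\frac{\bbE(V_+-V)^2}{2V}+2V\,\bbE|\xi|^2 . \]
We obtain
\[ \bbE\big[V_+|g'+\xi|^2\big]\le(1-\omega)V|g'|^2+2V|g'|\,|\bbE\xi|+Cd^2r\,\bbE|\xi|^2 . \]
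By \eqref{W}, $\omega\gtrsim\Xi r/d$. We fix $\g$ so small that $2\g r/d\le\omega/2$ always. With
$\nu=\omega/8+\g/(16m)$ we then have $\overline\Omega(1-\omega)\le(1-2\nu)\Omega$. Hence
\[ \overline\Omega\,\bbE\big[V_+|g'+\xi|^2\big]\le(1-\nu)\,\Omega V|g'|^2
+\frac{4\Omega V}\nu|\bbE\xi|^2+C\Omega d^2r\,\bbE|\xi|^2 . \]
Now $\nu V\ge d^3r^3\Xi/(16V)\gtrsim dr^2\Xi$, and by \eqref{Om}
\[ \frac{\Omega V}\nu\lesssim\frac{\Omega\,d^3}{\Xi+d/(rm)}\lesssim m^\g d^3\,\Xi^{-1/2}. \]
Integrating, and using Lemmas \ref{Lsource} and \ref{Ltrace}, we arrive at
\begin{equation}\label{energy}
\bbE\cE_{n+1}\le\cE_n-\frac{\cD_n}C+\frac C{\theta^2}\,m^\g\|\psi_n\|_2^2,\qquad
m^\g\|\psi_n\|_2^2\lesssim\a^2\big(\cD_n+m^\g g_n(\infty)^2\|\rho_n\|_2^2\big).
\end{equation}

\emph{Summation.} With full expectations and sums over $n<N$, let
\[ D=\bbE\sum\cD_n,\qquad \Psi=\bbE\sum m^\g\|\psi_n\|_2^2,\qquad
J=\bbE\sum m^\g g_n(\infty)^2\|\rho_n\|_2^2 . \]
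For $q$ large, \eqref{energy} gives
\begin{equation}\label{closing}
D\lesssim\cE_0+q^{-2}J,\qquad \Psi\lesssim\a^2(D+J).
\end{equation}
The process $A_n=(|g(\infty)|+\sum_{j<n}|\psi_j(x_{j+1})|)^2$ is adapted and increasing, and it
dominates $g_n(\infty)^2$. By the Cauchy-Schwarz inequality,
$\bbE A_N\le2g(\infty)^2+C(T)\rb^{\,\g-1}\Psi$. Sum by parts, with $A_{-1}=0$, and apply \eqref{rho2}
from each time $j$. This gives
\[ \bbE\sum_{n<N}A_n\|\rho_n\|_2^2=\bbE\sum_{j<N}(A_j-A_{j-1})\sum_{j\le n<N}\|\rho_n\|_2^2
\le C(T)\,\rb\,\bbE A_N . \]
Hence $J\le C(T)(\rb^{\,1-\g}g(\infty)^2+\Psi)$. Insert this in \eqref{closing}, with $q$ large and
$\a$ small in terms of $T$. We get $D\lesssim\rb^{\,1-\g}\cN^2$ and
$\Psi\le C(T)\a^2\rb^{\,1-\g}\cN^2$, and so $\bbE A_N\lesssim\cN^2$.

Finally, $\{y>\rb^{1/4}\}\subset\cU_n$ by \eqref{sizes}. On this set \eqref{slow} and \eqref{Om} give
\[ \Omega\,d\,r^2\ge s^\g y\,r^2\gtrsim\rb^{\,-\g}r_n(\infty)^2(y\wedge1)^{1+\g+3\e}. \]
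As $1+\g+3\e\le3/2$, the first claim follows from the bound on $D$.
\end{proof}

\section{Convergence to a disc}\label{S5}
The state $\ell_n$ determines $\Phi_n$ only up to a translation, so we also follow the centre. Write
$\Phi_n(w)=R_n(w+p_n+O(1/w))$ and $F^{(\l)}(w)=e^\l(w+b(\l)+O(1/w))$. Then $b(\l)$ is the coefficient
of $e^{iz}$ in $-ik_\l$, so $|b(\l)|+\l|b'(\l)|\lesssim\l$ by \eqref{far}. We have
\begin{equation}\label{centre}
p_n=\frac{R_0}{R_n}\,p_0+B_n,\qquad B_0=0,\qquad B_n=e^{-c_n}B_{n-1}+b(c_n)e^{i\Theta_n},
\end{equation}
and $|B_n|\lesssim1$. Recall that $\log R_n=\ell_n(\infty)$ and $r_n(\infty)=cR_n^{-\a}$. Set
$\kappa=\g/10$.

\begin{Proposition}\label{Pblock}
For $T$ large enough the following holds. Start from any $\ell\in\cK$, and let $\rb=r(\infty)$ and
$N=\lceil T/\rb\rceil$. Then
\[ \frac1N\sum_{n<N}\bbE\Big[\frac{r_n(\infty)^2}{\rb^2}\,\|\ell_n'\|^2\Big]
\le\frac{\|\ell'\|^2}{40}+\rb^{\,\kappa}. \]
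Moreover, for $n\le N$, we have $\bbE|B_n|^2\lesssim\|\ell'\|^2+\rb^{\,\kappa}$ and
$\operatorname{Var}(\log R_n)\le\rb^{\,\kappa}$.
\end{Proposition}
\begin{proof}
Let $O_n=(r_n(\infty)/\rb)\,\ell_n'\mathbf 1_{y>\rb^{1/4}}$. Along a path of initial states,
\[ \partial_tO_n=\frac{r_n(\infty)}\rb\big(g_n'-\a g_n(\infty)\ell_n'\big)\mathbf 1_{y>\rb^{1/4}},
\qquad |\partial_tB_{n+1}|\le|\partial_tB_n|+C|\psi_n(x_{n+1})| . \]
Thus Proposition \ref{Plin}, with \eqref{low} and $\a^2\le1/T$, gives
\begin{equation}\label{grad}
\frac1N\sum_{n<N}\bbE\|\partial_tO_n\|^2\lesssim\frac{\cN^2}T,\qquad
\bbE|\partial_tB_n|^2+\bbE|\partial_t\log R_n|^2\lesssim\cN^2 .
\end{equation}

\emph{Variances.} The Efron-Stein inequality \cite[Section 3.1]{BLM} states that
$\operatorname{Var}F\le\sum_j\bbE|F-F^{(j)}|^2$ for a function $F$ of independent variables, where
$F^{(j)}$ is any function not depending on the $j$-th variable. It extends to Hilbert space valued
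$F$ by summing over coordinates. We take for $F^{(j)}$ the value obtained when the $j$-th particle is
omitted.

Condition on the first $j$ angles, and let $t$ run over $[0,1]$ in \eqref{step} at the $j$-th step.
This is a path in $\cK$ by Lemma \ref{Lstep}. By \eqref{rlow}, Proposition \ref{Plin} applies to the
subsequent evolution. With $k_1=k_\l(\cdot-x)$, the derivative of the path is
\[ g=(\ell'\circ f)\,k_1+k_1'/f'-ik_1,\qquad g(\infty)=\l . \]
Also $|\partial_tB_j|\lesssim\l\le\cN$, so \eqref{grad} still holds. By \eqref{class} and
\eqref{kbound}, $g'$ satisfies the bounds \eqref{xi} with $\l$ in place of $\psi(x)$. Take
$m_0=\rb^{\,-3/4}$. Then \eqref{Om}, \eqref{basic} and \eqref{sizes} give
\[ \cN^2\lesssim\l^2\,\rb^{\,\g/4-1}\lesssim\rb^{\,1+\g/8}. \]
Integrate \eqref{grad} in $t$ and sum over $j\le N$. We find that the variances of $B_n$ and
$\log R_n$, and the average over $n<N$ of the variances of $O_n$, are all $O(T\rb^{\,\g/8})$.

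\emph{Means.} Consider the path $\ell(\cdot+it)$, $0\le t<\infty$, which corresponds to the maps
$e^{-t}\Phi(e^tw)$. It lies in $\cK$ and tends to a constant state. From a constant state the law of
the chain is rotation invariant. So in that case $\bbE B_n=0$. Also $\bbE O_n=0$, because
$\bbE[r_n(\infty)\ell_n'(z)]$ is then holomorphic, independent of $x$ and zero at $\infty$.

On this path $g=i\ell'(\cdot+it)$ and $g(\infty)=0$. Take $m_0=1/\rb$. Translating by $it$ and using
\eqref{slow}, we get
\[ \cN^2\lesssim\iint_{\cU\cap\{y>t\}}d^{15/8}(1+d)^{5/8}\,|\ell''|^2 , \]
where $d$ and $\cU$ refer to $\ell$. For $t\le\rb^{1/4}$, \eqref{class} gives
$\cN^2\lesssim t^{-9/8}$. For $t\ge\rb^{1/4}$ we have $d\asymp y$ in the integral. Write
\begin{equation}\label{fourier}
\ell'(z)=\sum_{j\ge1}a_je^{ijz},\qquad\text{so that}\qquad
\|\ell'\|^2\asymp\sum_{j\ge1}j^{-5/2}|a_j|^2 .
\end{equation}
Since $j^{9/2}e^{-2jy}\lesssim y^{-9/2}e^{-y}$, we obtain
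$\cN^2\lesssim t^{-13/8}e^{-t/2}\|\ell'\|^2$. Altogether
$\int_0^\infty\cN\,\dd t\lesssim\|\ell'\|+\rb^{1/10}$. By \eqref{grad} and Minkowski's inequality,
\[ \frac1N\sum_{n<N}\|\bbE O_n\|^2\lesssim\frac{\|\ell'\|^2+\rb^{1/5}}T,\qquad
|\bbE B_n|^2\lesssim\|\ell'\|^2+\rb^{1/5}. \]
By \eqref{low}, the region $y\le\rb^{1/4}$ contributes $O(\rb^{1/8})$ to $\|\ell_n'\|^2$. The result
follows on taking $T$ large and $c_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Blocks.} In the setting of Proposition \ref{Pblock}, let $N/2\le n\le N$. By \eqref{rho2},
$\bbE\log(R_N/R_0)\lesssim T$. The conditional mean of $c_{j+1}$ is
$h_j(\infty)\gtrsim r_j(\infty)$, and $\bbE r_j(\infty)\ge\rb e^{-C\a T}$ for $j\le N$ by Jensen's
inequality. Hence $\bbE\log(R_n/R_0)\asymp T$. We now fix $T$, large enough for Proposition
\ref{Pblock} and for this mean to be at least $2$. From here on constants may depend on $T$. By
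Chebyshev's inequality there is a constant $T'$ such that
\begin{equation}\label{good}
1\le\log(R_n/R_0)\le T'\quad\text{with probability at least }1-\rb^{\,\kappa}.
\end{equation}

Start from any $\ell\in\cK$, with $|p_0|\lesssim1$, and put $n_0=0$. Given the process up to time
$n_j$, let $\rb_j=r_{n_j}(\infty)$ and $N_j=\lceil T/\rb_j\rceil$. Choose $n_{j+1}-n_j$ uniformly
among the integers in $[N_j/2,N_j)$, independently of the later angles. Call block $j$ \emph{good} if
$1\le\log(R_{n_{j+1}}/R_{n_j})\le T'$. Let $E_j$ be the event that blocks $0,\dots,j-1$ are good, and
let $E=\bigcap_jE_j$. Put $\eta_j=\rb_0e^{-\a j}$. On $E_j$ we have
\begin{equation}\label{eta}
\eta_j^{T'}\le\rb_j\le\eta_j .
\end{equation}
So \eqref{good} gives $\mathbb P(E^c)\le\sum_j\eta_j^\kappa\le C(\a)\rb_0^{\,\kappa}$. During a good
block $r_n(\infty)^2$ changes by a factor at most $e^{2\a T'}\le2$, and
$1/\rb_{j+1}-1/\rb_j\asymp\a/\rb_j\asymp\a(n_{j+1}-n_j)$. Therefore, on $E$,
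\begin{equation}\label{growth}
1/r_n(\infty)\asymp1/\rb_0+\a n\qquad\text{for all }n .
\end{equation}

\emph{Contraction.} Let $v_j=\bbE[\|\ell_{n_j}'\|^2;E_j]$ and $v_j'=\bbE[|p_{n_j}|^2;E_j]$. There are
at least $N_j/3$ choices for $n_{j+1}$. So Proposition \ref{Pblock} and \eqref{centre} give
\[ v_{j+1}\le6\Big(\frac{v_j}{40}+\eta_j^\kappa\Big),\qquad
v_{j+1}'\le\frac2{e^2}\,v_j'+C(v_j+\eta_j^\kappa). \]
Hence $v_j+v_j'\lesssim A\eta_j^\kappa$, where $A=1+(v_0+v_0')\rb_0^{\,-\kappa}$. Put
$\Delta_n=\|\ell_n'\|+|p_n|$. A further application of Proposition \ref{Pblock} gives
\[ \bbE\Big[\rb_j\sum_{n_j\le n<n_{j+1}}\Delta_n^2\,;\,E_{j+1}\Big]\lesssim A\eta_j^\kappa . \]
Thus, on $E$ and outside an event $E_j'$ of probability $O(A\eta_j^{\kappa/2})$, we have
$\rb_j\sum\Delta_n^2\le\eta_j^{\kappa/2}$ in block $j$. In that case each time $n$ in the block is
within $O(\eta_j^{\kappa/4}/\rb_j)$ steps of a time $n'$ in the block with
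$\Delta_{n'}\le\eta_j^{\kappa/8}$. By \eqref{sizes} and \eqref{eta}, the capacity added between these
two times is $O(\eta_j^{\kappa/4-\e T'})=O(\eta_j^{\kappa/8})$. Let $y_0=\eta_j^{\kappa/32}$. By
\eqref{step}, \eqref{koebe} and \eqref{kbound}, a particle of capacity $\l$ changes $p_n$ by $O(\l)$,
and $\ell_n'\mathbf 1_{y>y_0}$ by $O(\l y_0^{-3})$ in norm. With \eqref{low} we conclude that
$\Delta_n\lesssim\eta_j^{\kappa/128}$. By \eqref{eta}, on $E\setminus E_j'$ and throughout block $j$,
\begin{equation}\label{small}
\Delta_n\lesssim e_n^2,\qquad\text{where}\quad e_n=r_n(\infty)^{\kappa_0},\quad
\kappa_0=\frac\kappa{256\,T'} .
\end{equation}

\emph{Geometry.} By \eqref{fourier} and the Cauchy-Schwarz inequality,
$|\ell(z)-\ell(\infty)|\lesssim y^{-3/4}\|\ell'\|$. Also $\Phi_n'/R_n-1$ vanishes to second order at
$\infty$. So \eqref{small} and Schwarz's lemma give $|\Phi_n'(w)/R_n-1|\lesssim e_n|w|^{-2}$ for
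$|w|\ge1+e_n$. Integrating,
\[ |\Phi_n(w)-R_nw|\lesssim e_nR_n\qquad(|w|\ge1+e_n). \]
It follows that $K_n$ lies in the disc of radius $(1+Ce_n)R_n$ about $0$. By Koebe's one-quarter
theorem, $\dist(\Phi_n(w),K_n)\lesssim e_nR_n$ when $|w|=1+e_n$. So every point of the circle of
radius $R_n$ is within $Ce_nR_n$ of $K_n$. Now the clusters increase, the sequence
$e_nR_n=c^{\kappa_0}R_n^{1-\a\kappa_0}$ increases, and $R_{n+1}-R_n\lesssim e_nR_n$. Hence, if
\eqref{small} holds for all $n$, then
\begin{equation}\label{haus}
d_H(K_n/R_n,\overline\bbD)\lesssim e_n\qquad\text{for all }n .
\end{equation}
If \eqref{small} holds for all large $n$ and $R_n\to\infty$, then \eqref{haus} holds for all large
$n$.

For the model started from the disc, $\rb_0=c$ and $A=1$. Summing the probabilities of $E^c$ and of
the events $E_j'$, we obtain (i) from \eqref{growth} and \eqref{haus}.

For (ii), note that $r_n(\infty)\to0$ uniformly in the angles, because
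$c_{n+1}\gtrsim r_n(\infty)^{1+\e}$. Apply the above argument from a late deterministic time,
conditionally on the past. Then $A$ is finite, so by the Borel-Cantelli lemma only finitely many
$E_j'$ occur. Thus the conclusions of (ii) hold almost surely on $E$. Since
$\mathbb P(E^c)\le C(\a)\rb_0^{\,\kappa}$ can be made arbitrarily small by starting late, they hold
almost surely.
\end{proof}

\section{Further developments}\label{S6}

\subsection*{Slits with $\s=0$}
The tail condition \eqref{tail} ensures that exposed parts of the boundary are smoothed faster than
they are compressed. Without smoothness at the particle scale, $g$ need not be square integrable on
the boundary, and coupling through common angles seems unsuitable. Does Theorem \ref{main} hold for
slits with $\a_0$ independent of $\s\in[0,1]$?

\subsection*{The range of $\a$}
We use the smallness of $\a$ on all scales. On large scales the linear analysis of \cite{NST2}
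suggests that $\a<1$ should suffice. At the particle scale we know of no mechanism for loss of memory
when $\a$ is not small.

\subsection*{Speed and fluctuations}
Our assumptions let the shape of a particle vary with its capacity, and we have not shown that
$R_n/n^{1/\a}$ converges. For particles of a fixed shape we expect a limit which depends on that
shape. We also expect fluctuations of order $\sqrt c$, described by the equation of \cite{Si} with
the drift multiplied by $1-\a$, as in \cite{NST2}, and with a renormalised noise.

\appendix
\section{Examples}\label{Aex}
We use the bounds $|\sS(z)|\lesssim1+1/\la z\ra$ and
$|\sS^{(j)}(z)|\lesssim e^{-|y|/2}\la z\ra^{-1-j}$ for $1\le j\le4$. Write $\d=\sqrt\l$ and
$L=\la z\ra+\d$.

\subsection*{The particles \eqref{example}}
Here $k_\l(z)=\l\int\sS(z+is\d)\,\nu(\dd s)$, where $\nu(\dd s)=2^{-1/2}s^{-3/2}\dd s$ is a probability
measure on $[2,\infty)$. On $\overline\bbH$ we have $|k_\l'|\le\l/(2\sinh^2\d)\le1/2$. Moreover,
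\[ |\sS^{(j)}(z+is\d)-\sS^{(j)}(z+i\d)|+s\d\,|\sS^{(j+1)}(z+is\d)|\lesssim(s\d\wedge L)\,L^{-2-j}, \]
and $\int(s\d\wedge L)\,\nu(\dd s)\lesssim(\d L)^{1/2}$. This gives \eqref{far} for $k_\l$ and
$\dot k_\l$, with $\beta=3/2$. For real $z$, the values $s\in[2L/\d,4L/\d]$ contribute
$\gtrsim\l L^{-1}(\d/L)^{1/2}$ to $\Im k_\l$, which is \eqref{tail}.

\subsection*{Slits}
The slit map $f_\l(z)=z+k_\l(z)$ satisfies $\cos(f_\l/2)=e^{\l/2}\cos(z/2)$, so
$\partial_\l f_\l=\sS(f_\l)$. Thus $k_\l=\int_0^\l\sS(f_t)\,\dd t$ and $\dot k_\l=\l\sS(f_\l)$. Let $A$
be a large constant. For complex $z$ with $\la z\ra\ge A\d$, the differential equation gives
$|f_t(z)-z|\lesssim\l(1+1/\la z\ra)$. So $k_\l$ and $\dot k_\l$ both equal
$\l\sS(z+i\d)+O(\d^3L^{-2})$ there. For $y\ge\s\d/4$ both are $O(\d)$, since $\Im f_t\ge y$. Cauchy's
estimates now give \eqref{far}, for any $\s>0$ and $\beta\in(1,2)$. The disc with a radial slit is
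starlike, so $\Re f_\l'>0$. Also $\Re f_\l'\ge1/2$ when $\la z\ra/\d$ is large. The lower bound on
$\Re f_\l'$ for $y\ge\s\d/2$ follows by Harnack's inequality.

\begin{Remark}
For any $a>0$, the rounded slits $k_\l(\cdot+ia\sqrt\l)$ satisfy all our conditions with $\s=0$,
except \eqref{tail}. The conditions are convex in $k_\l$. Hence any mixture of a rounded slit with an
arbitrarily small positive multiple of \eqref{example} satisfies Assumptions \ref{As1} and \ref{As2}
with $\s=0$.
\end{Remark}

\section{Proof of Lemma \ref{Lharm}}\label{Aharm}
Let $\s>0$. Then $\partial\cU$ is the graph of $\phi=\s\sqrt\rho$, which is defined implicitly by
$y=\s\d(x+iy)$. By \eqref{class}, $|\phi'|\lesssim\a$ and $|\phi''|\lesssim\a/\phi$. Let $z\in\cB$ and
$|z'-z|\le y/4$. By \eqref{koebe}, $y'/\d(z')\ge2\s$. Since $y\,\partial_y\log(y/\d)=1+O(\a)$, it
follows that $y'\ge\frac32\phi(x')$. Hence $\dist(z',\partial\cU)\asymp y$.

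Let $\chi:\bbH\to\cU$ be a conformal map commuting with translation by $2\pi$, and put
$\Upsilon=\Im\chi^{-1}$. Then $y-\Upsilon$ is the bounded harmonic function with boundary values
$\phi$. By Beurling's estimate, the harmonic measure from $z$ of the part of $\partial\cU$ at distance
more than $s$ is $O((y/s)^{1/2})$. With \eqref{slow}, this gives
$0\le y-\Upsilon\lesssim\d\,(y/\d)^\e$. Hence $\Upsilon\asymp y\asymp\dist(z,\partial\cU)$ when $y/\d$
exceeds a large constant. Near any other point, $\partial\cU$ has curvature $O(1/\d)$ on the scale
$\d$. Harnack's inequality, and comparison with interior and exterior tangent discs, then give
$\Upsilon\asymp\dist(z,\partial\cU)$ there too. By Koebe's theorem $|\chi'|\asymp1$. As $\cU$ lies
above a Lipschitz graph, $\chi$ is bi-Lipschitz.

In particular, for $z\in\cB$, the harmonic measure of $\cU$ from $z$ has density
$\asymp y/|z-\hat x|^2\asymp y/|z-x|^2$ with respect to $\dd x$, where we used \eqref{slow2}. It is
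thus comparable to the Poisson kernel of $\bbH$. Since $r$ is subharmonic, the last two claims follow
on $\cB$. On $\cU\setminus\cB$ we have $y\asymp\d$. There \eqref{slow2} shows directly that the Poisson
integrals of $\rho$ and $\rho^q$ are comparable to $r$ and $r^q\le H$ respectively. \qed

\end{document}
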